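\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathscr A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\eps}{\varepsilon}

\title{\textsc{Free Uniform Spanning Forests of\\ One-Ended Transitive Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

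\begin{document}
\maketitle

\begin{abstract}
We prove that the free uniform spanning forest of a one-ended transitive graph is connected if and only if the graph is planar or has at most quartic volume growth. The known connectivity theorems, for graphs of low dimension and for planar graphs, therefore account for every connected example in this class. Unimodularity is not assumed.

We also determine, up to finite index, which finitely presented groups have a Cayley graph whose free uniform spanning forest is connected. They are the free products of surface groups and nilpotent groups of at most quartic growth.
\end{abstract}

\section{Introduction}

Exhaust an infinite, connected, locally finite graph $G$ by finite connected subgraphs, and choose a spanning tree of each one uniformly at random. These trees converge in distribution to the \textbf{free uniform spanning forest (FUSF)} of $G$. If the complement of each subgraph is contracted to a single vertex instead of being deleted, the limit is the \textbf{wired uniform spanning forest (WUSF)}. The most basic question about either limit is whether it is still a tree. Pemantle \cite{Pem91} showed that on $\Z^d$, where the two forests agree, the answer is yes exactly when $d\leq4$. Benjamini, Lyons, Peres and Schramm \cite{BLPS} settled the question for the WUSF of every graph, in terms of intersections of random walks. For a \textbf{transitive} graph, that is, one whose automorphism group acts transitively on the vertices, their criterion says that the WUSF is connected almost surely (a.s.) if and only if the graph has \textbf{at most quartic growth}, meaning that balls of radius $r$ have $O(r^4)$ vertices.

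No such criterion has been available for the FUSF. Since it dominates the WUSF, it is connected on transitive graphs of at most quartic growth. Planarity gives a second reason for connectivity, which applies even to graphs of exponential growth. Hutchcroft and Nachmias \cite{HN} proved that the FUSF is a.s.\ connected on every bounded degree graph that can be drawn in the plane without accumulation points, and Angel, Hutchcroft, Nachmias and Ray \cite{AHNR} proved a counterpart for unimodular random maps. The paper \cite{HN} points out the lack of both a characterisation of connectivity and a zero-one law for it, and closes by asking how far planarity can be relaxed. The zero-one law has recently been proved by Li and Yu \cite{LY}, and Gwynne and Sung \cite{GS} have constructed the FUSF from a random walk reflected at infinity.

There have been few ways to show that the FUSF is \emph{not} connected. One can reduce the question to the WUSF, or show that the graph has no invariant random spanning tree at all, as in \cite{PP}. Beyond these, Pete and Tim\'ar \cite{PT} proved that the FUSF is disconnected on certain products of a regular tree with a finite graph, by an argument that uses the tree structure of these products.

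Our first theorem characterises connectivity on all transitive graphs that are \textbf{one-ended}, meaning that deleting finitely many vertices always leaves exactly one infinite component. It says that the two known reasons for connectivity are the only ones.

\begin{thm}\label{T:main}
Let $G$ be a one-ended transitive graph. If $G$ is planar or has at most quartic growth, then its free uniform spanning forest is connected almost surely. Otherwise it is disconnected almost surely.
\end{thm}

On Cayley graphs, and more generally on unimodular transitive graphs, a disconnected FUSF has infinitely many components \cite{HN17,Timar}. Theorem~\ref{T:main} has new content when the free and wired forests differ, which for a Cayley graph means that the group has positive first $\ell^2$-Betti number. For example, it shows that the FUSF has infinitely many components on every Cayley graph of $\langle a,b,c\mid [[a,b],c]\rangle$.

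Thomassen \cite{Tho} proved that a non-planar one-ended transitive graph has an \textbf{infinite complete minor}, that is, infinitely many disjoint connected sets of vertices, any two of which are joined by an edge. Theorem~\ref{T:main} is therefore a consequence of the results of \cite{BLPS,HN} and the following statement.

\begin{thm}\label{T:minor}
Let $G$ be a one-ended transitive graph with an infinite complete minor. If the free uniform spanning forest of $G$ is connected almost surely, then it has the same law as the wired uniform spanning forest.
\end{thm}

Here is the idea of the proof. Suppose that the FUSF is a tree $T$. Deleting an edge splits $T$ in two, and we call the set of edges of $G$ between the two halves a \emph{wall}. Since $T$ is uniform, the deleted edge could equally well have been any other edge of the wall. This symmetry converts the finiteness of the paths in $T$ into the statement that walls grow sublinearly in a natural metric. A counting argument then bounds the number of directions in which a wall can go to infinity. On the other hand, a complete minor lets us distribute any finite set of ends of $T$ between the two sides of a wall as we please, by changing finitely many edges. The bound for one wall thus becomes a bound for all the walls of $T$ together. This forces the space of harmonic Dirichlet functions to be finite-dimensional, and hence trivial.

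\subsection{Groups with a connected free forest}

For graphs with infinitely many ends, connectivity depends on finer information. On a fixed product of a tree with a finite graph, it can be changed by varying the edge conductances \cite{PT,ABIT}. We can nevertheless say which groups admit a connected FUSF.

A finitely generated group is \textbf{accessible} if it acts on a tree with finitely many orbits of edges, with finite edge stabilisers, and with vertex stabilisers that are finite or are finitely generated and one-ended. Finitely presented groups are accessible \cite{Dun85}, and so are finitely generated groups whose finite subgroups have bounded order \cite{Lin}. A \textbf{surface group} is the fundamental group of a closed orientable surface of positive genus.

\begin{thm}[Classification of groups]\label{T:groups}
Let $\Gamma$ be an infinite accessible group. The following are equivalent.
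\begin{enumerate}
\item Some finite index subgroup of $\Gamma$ has a Cayley graph whose free uniform spanning forest is connected almost surely.
\item Some finite index subgroup of $\Gamma$ is a free product of finitely many groups, each of which is a surface group or a nilpotent group of at most quartic growth.
\end{enumerate}
\end{thm}

Up to finite index, the infinite nilpotent groups in question are $\Z$, $\Z^2$, $\Z^3$, $\Z^4$ and the discrete Heisenberg group. For every infinite accessible group not covered by the second condition, the FUSF has infinitely many components whichever finite generating set is used.

\subsection*{Organisation}
Section~\ref{S:background} collects definitions and the results that we quote, and proves one identity for determinants. Theorems~\ref{T:main} and~\ref{T:minor} are proved in Section~\ref{S:main}, and Theorem~\ref{T:groups} in Section~\ref{S:groups}. Section~\ref{S:end} discusses what remains true, and what remains open, without accessibility.

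\section{Background and definitions}\label{S:background}

\subsection{Notation}
Throughout, $G=(V,E)$ is an infinite, simple, connected, locally finite graph with a fixed vertex $o$. We write $d$ for its graph distance and $B(r)$ for the ball of radius $r$ about $o$, and $x\to\infty$ means $d(o,x)\to\infty$. For $A\subseteq V$, we write $G[A]$ for the induced subgraph and $\partial A$ for the set of all endpoints of edges between $A$ and $V\setminus A$.

Spanning subgraphs are identified with their edge sets. We write $F+e$ and $F-e$ for the addition and deletion of an edge, and $F\setminus S$ for the deletion of a set of vertices. If $T$ is a spanning tree and $S$ is the vertex set of a finite subtree, the components of $T\setminus S$ are the \textbf{branches} at $S$. There are finitely many of them, and each is attached to $S$ by exactly one edge of $T$.

\subsection{Uniform spanning forests}\label{S:usf}
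General references are \cite{BLPS} and \cite[Chapters 4 and 10]{LP}. Fix an exhaustion of $G$ by finite connected induced subgraphs $G_n$ containing $o$, and let $T_n$ be a uniform spanning tree of $G_n$. We write $T$ for the FUSF, which is the weak limit of $T_n$. It stochastically dominates the WUSF.

\begin{thm}[{\cite[Section 8 and Corollary 9.6]{BLPS}}]\label{T:BLPS}
Let $G$ be transitive. Every automorphism-invariant event has probability zero or one under the FUSF. The WUSF is a.s.\ connected if $G$ has at most quartic growth, and a.s.\ has infinitely many components otherwise.
\end{thm}

Orient each edge arbitrarily and set $\nabla\phi(e)=\phi(e^+)-\phi(e^-)$. Let $\cD\subseteq\ell^2(E)$ be the closed subspace of square-summable gradients, let $\cD_0$ be the closure of the gradients of finitely supported functions, and let $\cH$ be the orthogonal complement of $\cD_0$ in $\cD$. Thus $\cH$ consists of the gradients of harmonic Dirichlet functions. We write $P_{\cD}$ and $P_{\cH}$ for the orthogonal projections. We use two facts from \cite[Section 7]{BLPS}. First, the FUSF and WUSF have the same law if and only if $\cH=\{0\}$. Second, the projection of $\one_e$ onto the space of gradients on $G_n$ converges to $P_{\cD}\one_e$.

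Suppose that $T$ is connected a.s., and let $X\subset V$ be finite. Then \emph{the subtree of $T_n$ spanned by $X$ converges in total variation to the subtree of $T$ spanned by $X$}. Indeed, there are countably many finite trees $t$ that contain $X$ and have all their leaves in $X$, and the spanned subtree equals $t$ exactly when the finitely many edges of $t$ are present.

For a spanning tree $t$, let $\chi_t(x,e)\in\{-1,0,1\}$ be the signed number of times that the path in $t$ from $o$ to $x$ crosses $e$. The following is a case of the mean projection formula of Lyons \cite{Lyons}, and for $m=1$ is due to Kirchhoff. We include the short proof.

\begin{lem}\label{L:det}
Suppose that $T$ is connected a.s., and let $v_e(x)=\E[\chi_T(x,e)]$. Then $\nabla v_e=P_{\cD}\one_e$, and for all edges $e_1,\dots,e_m$ and vertices $x_1,\dots,x_m$,
\begin{equation}\label{E:det}
\det\big(v_{e_i}(x_j)\big)_{i,j\leq m}=\E\Big[\det\big(\chi_T(x_j,e_i)\big)_{i,j\leq m}\Big].
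\end{equation}
\end{lem}

\begin{proof}
By the convergence statements above, it suffices to prove the lemma on a finite connected graph. We may assume that no $x_j$ is $o$. Let $D$ be the matrix of $\nabla$ acting on functions that vanish at $o$. For a set $t$ of $|V|-1$ edges, let $D_t$ be the square matrix formed by the corresponding rows. If $t$ is not a spanning tree then $\det D_t=0$. If it is, then $\det D_t=\pm1$ and the entries of $D_t^{-1}$ are the numbers $\chi_t(x,e)$. For any matrix $M$ of the same shape as $D$, the Cauchy--Binet formula gives
\[
\det\big(D^\top(D+M)\big)=\sum_t\det(D_t)\det(D_t+M_t)=\sum_{t\text{ a spanning tree}}\det(I+\chi_tM).
\]
Dividing by the same identity with $M=0$, we get $\E[\det(I+\chi_TM)]=\det(I+vM)$, where $v=(D^\top D)^{-1}D^\top$. Take $M=\sum_i s_i\one_{e_i}\one_{x_i}^\top$ and compare the coefficients of $s_1\cdots s_m$. The case $m=1$ shows that $v(x,e)=v_e(x)$, and the general case is then \eqref{E:det}. Finally, $Dv$ is the orthogonal projection onto the gradients.
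\end{proof}

\subsection{The mass-transport principle}
Let $G$ be transitive. The \textbf{weight} of a vertex $x$ is
\[
\mu(x)=\frac{|\Stab(x)\,o|}{|\Stab(o)\,x|},
\]
where the stabilisers are taken in $\Aut(G)$, and we write $\mu(A)=\sum_{x\in A}\mu(x)$. The ratio $\mu(y)/\mu(x)$ is invariant under automorphisms, so that neighbours have comparable weights. On a Cayley graph all weights equal one.

Let $\nu$ be an $\Aut(G)$-invariant $\sigma$-finite measure on subgraphs of $G$, and let $m(F,x,y)\geq0$ be measurable and invariant under the diagonal action of $\Aut(G)$. We think of $m(F,x,y)$ as the mass sent from $x$ to $y$. The \textbf{mass-transport principle} (\cite{BLPS99}, \cite[Section 8.2]{LP}) states that
\begin{equation}\label{E:mtp}
\int\sum_{y}m(F,o,y)\,d\nu=\int\sum_x m(F,x,o)\,\mu(x)\,d\nu .
\end{equation}
This is an identity for the invariant function $\int m\,d\nu:V^2\to[0,\infty]$, so it does not matter that $\nu$ may be infinite.

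A set $A\subseteq V$ is \textbf{light} if $\mu(A)<\infty$, and is \textbf{vanishing} if for each $t>0$ it has only finitely many vertices of weight at least $t$. On a Cayley graph both conditions mean that $A$ is finite. The use of vanishing sets in place of finite ones comes from the work of Tserunyan and Tucker-Drob and of Chen, Terlov and Tserunyan on measured graphs; see \cite{CTT}.

\subsection{Ends and minors}
A \textbf{ray} is a one-way infinite simple path. Two rays belong to the same \textbf{end} if there are infinitely many disjoint paths between them, where paths of length zero are allowed. A sequence of vertices \textbf{converges} to an end if, for each finite set $K$, it eventually lies in the component of the complement of $K$ that contains the tails of the rays in that end. Every sequence that leaves all finite sets has a subsequence converging to an end.

The ends of a spanning forest $F$ with finitely many components are the ends of those components. Each end $\xi$ of $F$ \textbf{lies in} the end of $G$ that contains its rays, and a sequence converging to $\xi$ in $F$ converges to that end in $G$. If two such forests differ in finitely many edges, then their ends are naturally identified and have the same convergent sequences.

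We call an end $\omega$ of $G$ a \textbf{clique end} if for every $k$ there are $k$ disjoint connected sets of vertices that are pairwise joined by edges and each contain a ray of $\omega$. By local finiteness, the sets forming an infinite complete minor are infinite, and so contain rays. Hence, if a one-ended subgraph of $G$ has an infinite complete minor, then its rays belong to a clique end of $G$.

\begin{thm}[Thomassen \cite{Tho}; see also \cite{EGL}]\label{T:Thomassen}
Every one-ended transitive graph either is planar or has an infinite complete minor.
\end{thm}

\begin{thm}[Babai \cite{Babai97}]\label{T:Babai}
Every planar one-ended transitive graph is the graph of a locally finite tiling of the Euclidean or hyperbolic plane by compact tiles, on which its automorphisms act by isometries.
\end{thm}

In particular, a one-ended group with a planar Cayley graph acts properly and cocompactly on one of these planes. It is therefore \textbf{virtually} a surface group, meaning that it has a surface subgroup of finite index.

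\section{Connectivity on one-ended graphs}\label{S:main}

In this section we prove Theorem~\ref{T:minor} and deduce Theorem~\ref{T:main}. In Sections~\ref{S:prelim}--\ref{S:minorproof} we assume that \emph{$G$ is transitive and its FUSF $T$ is connected a.s.} One-endedness is not used before Section~\ref{S:minorproof}.

\subsection{Preliminaries}\label{S:prelim}

Let $\Omega$ be the set of spanning forests of $G$ with exactly two components. The \textbf{wall} $W=W(F)$ of $F\in\Omega$ is the non-empty set of edges of $G$ that join the two components, and $V(W)$ is the set of their endpoints. We first construct a uniform measure on $\Omega$. Two-component forests of finite graphs are studied in \cite{KKW}, and exchanges of edges in infinite volume are used in \cite{HN17,Timar,LY}.

\begin{lem}\label{L:nu}
There is an $\Aut(G)$-invariant $\sigma$-finite measure $\nu$ on $\Omega$ such that
\begin{equation}\label{E:nu}
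\nu\big(e\in W,\ F\in\sA\big)=\P\big(e\in T,\ T-e\in\sA\big)
\end{equation}
for every edge $e$ and every Borel set $\sA\subseteq\Omega$. If $\nu(\sA)=0$, then a.s.\ no element of $\sA$ differs from $T$ in only finitely many edges.
\end{lem}

\begin{proof}
Let $e$ and $f$ be distinct edges of a cycle $C$. If $G_n$ contains $C$, then $t\mapsto t+f-e$ is a bijection from the spanning trees of $G_n$ with $t\cap C=C-f$ to those with $t\cap C=C-e$. Passing to the limit on cylinder events and then extending to Borel sets, we obtain
\begin{equation}\label{E:swap}
\P\big(T\cap C=C-f,\ T-e\in\sA\big)=\P\big(T\cap C=C-e,\ T-f\in\sA\big).
\end{equation}
The right side of \eqref{E:nu} defines a finite measure $\nu_e$ on $\{F:e\in W\}$. Summing \eqref{E:swap} over all cycles through $e$ and $f$ shows that $\nu_e$ and $\nu_f$ agree on $\{F:e,f\in W\}$. The countably many sets $\{F:e\in W\}$ cover $\Omega$, so there is a unique measure $\nu$ satisfying \eqref{E:nu}. It is invariant because the law of $T$ is.

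By \eqref{E:swap}, an almost sure property of $T$ is a.s.\ shared by every spanning tree obtained from $T$ by exchanging one edge for another, and hence by every spanning tree obtained through finitely many exchanges. These include all spanning trees $t$ that differ from $T$ in finitely many edges: if $f$ is in $t$ but not in $T$, then the cycle in $T+f$ has an edge $e\notin t$, and $T+f-e$ is closer to $t$. Now suppose that $\nu(\sA)=0$. Then $T$ a.s.\ has the property that $T-e\notin\sA$ for every $e\in T$. If $F\in\Omega$ differs from $T$ in finitely many edges, we apply this property to the spanning tree $F+e$, where $e\in W(F)$.
\end{proof}

By \eqref{E:nu}, we have
\begin{equation}\label{E:finite}
\nu\big(V(W)\cap B(R)\neq\emptyset\big)<\infty\qquad\text{for every }R\geq0.
\end{equation}
Given $e,f\in W(F)$, each component of $F$ contains one endpoint of $e$ and one of $f$. Let $d_F(e,f)$ be the sum of the lengths of the two paths in $F$ that join these pairs of endpoints. This defines a metric on $W$. Let $W_M$ be the graph with vertex set $W$ in which $e$ and $f$ are adjacent when $d_F(e,f)\leq M$.

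\begin{lem}[Walls grow sublinearly]\label{L:sublinear}
For $\nu$-a.e.\ $F$ and every integer $M\geq1$, all components of $W_M$ are finite.
\end{lem}

\begin{proof}
Fix an edge $e$, and let $\gamma$ be the path in $T$ between its endpoints, with length $|\gamma|$. For $f\in T$, we have $e\in W(T-f)$ if and only if $f\in\gamma$, and in that case $d_{T-f}(e,f)=|\gamma|-1$. Applying \eqref{E:nu} at the edge $f$ and summing over $f$ gives
\[
\int\one(e\in W)\,\#\{f\in W:d_F(e,f)<L\}\,d\nu=\E\big[\,|\gamma|\,\one(|\gamma|\leq L)\big].
\]
Since $\gamma$ is finite a.s., the right side is $o(L)$ as $L\to\infty$. If $e$ belongs to an infinite component of $W_M$, then the integrand on the left is at least $L/M$ for every $L$. This event is therefore $\nu$-null.
\end{proof}

\begin{lem}\label{L:light}
For $\nu$-a.e.\ $F$, if $V(W)$ is vanishing then it is light.
\end{lem}

\begin{proof}
If $V(W)$ is vanishing, then its vertices of maximal weight form a finite non-empty set $J$. On this event, let each vertex of $V(W)$ send mass $1/|J|$ to each vertex of $J$. The left side of \eqref{E:mtp} is finite by \eqref{E:finite}. The integrand on the right is $\mu(V(W))/|J|$ when $o\in J$. Hence $V(W)$ is light for a.e.\ $F$ with $o\in J$, and by invariance the same holds with any other vertex in place of $o$.
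\end{proof}

\subsection{Seams}

Let $F$ be a spanning forest with finitely many components. A \textbf{seam} of $F$ is an unordered pair $\{\xi,\xi'\}$ of distinct ends of $F$ for which there are edges $\{x_n,y_n\}$ of $G$ with
\[
x_n\to\xi\quad\text{and}\quad y_n\to\xi'\quad\text{in }F,\qquad\text{and}\qquad\inf_n\mu(x_n)>0 .
\]
The two ends of a seam lie in the same end of $G$, and we say that the seam lies in that end. Forests that differ in finitely many edges have the same seams.

The next proposition rests on the counting argument of Burton and Keane \cite{BK}. It is close in spirit to the theorem of Adams \cite{Adams} that amenable treeings have at most two ends, and to the weighted versions of that theorem discussed in \cite{CTT}.

\begin{prop}\label{P:four}
For $\nu$-a.e.\ $F$, at most four seams of $F$ have one end in each component of $F$.
\end{prop}

\begin{proof}
For a vertex $s$, call the components of $F\setminus\{s\}$ that are attached to $s$ in $F$ the \emph{arms} of $s$. Say that an arm is \emph{large} if its intersection with $V(W)$ is not vanishing, and that $s$ is a \emph{fork} if it has at least three large arms. If five seams had one end in each component, then they would use at least three ends of one of the components, and the vertex at which the rays towards these three ends diverge would be a fork. So it suffices to show that a.e.\ $F$ has no forks.

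Fix $R\geq0$. For each vertex $s$, let $W(s)$ be the finite set of edges of $W$ that have an endpoint within distance $R$ of $s$ in $F$. Let $S$ be the set of forks $s$ with $W(s)\neq\emptyset$. Every fork belongs to $S$ for some $R$, so we need only prove that $\nu(o\in S)=0$. By \eqref{E:finite}, this quantity is finite.

We first claim that, for a.e.\ $F$,
\begin{equation}\label{E:arms}
\text{every large arm of every $s\in S$ contains some $s'\in S$ with $\mu(s')\geq\tfrac23\mu(s)$.}
\end{equation}
Call an arm of $s\in S$ \emph{deficient} if it contains no such $s'$. Fix an integer $N$, and let $w\in V(W)$ send mass $\mu(s)/\mu(w)$ to $s\in S$ whenever $w$ lies in a deficient arm of $s$ and $\mu(s)\leq N\mu(w)$. Suppose that $w$ sends mass to two distinct vertices $s$ and $s'$. Since all three vertices are in one tree, either $s'$ is in the arm of $s$ that contains $w$, or $s$ is in the arm of $s'$ that contains $w$. The weights of $s$ and $s'$ therefore differ by a factor greater than $3/2$. Summing a geometric series, we see that $w$ sends total mass at most $3N$, so the left side of \eqref{E:mtp} is finite. The integrand on the right side is the number of vertices that send mass to $o$. If $o\in S$ has a large deficient arm, this number is infinite for some $N$. This proves \eqref{E:arms}.

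Next, fix an integer $M$. Join two vertices $s,s'\in S$ if they are in the same component of $F$ and $d_F(f,f')\leq M$ for all $f\in W(s)$ and all $f'\in W(s')$. Let $C_M(s)$ be the cluster of $s$ in the resulting graph on $S$. If we choose one edge from $W(s')$ for each $s'\in C_M(s)$, then the chosen edges lie in a single component of $W_M$, and each edge is chosen only finitely many times. By Lemma~\ref{L:sublinear}, all clusters are finite for a.e.\ $F$.

Call $s\in S$ \emph{$M$-good} if at least three of its arms contain a vertex of $C_M(s)$ of weight at least $\frac23\mu(s)$. This property is increasing in $M$. Any two vertices of $S$ in the same component of $F$ are joined once $M$ is large, so \eqref{E:arms} implies that every $s\in S$ is $M$-good for all sufficiently large $M$.

Let $C$ be a cluster, let $C'$ be its set of $M$-good vertices, and let $t>0$. Consider the finite subtree of $F$ spanned by $\{s\in C:\mu(s)\geq 2t/3\}$. Its leaves belong to this set. So does each vertex of $C'$ of weight at least $t$, and each of these has degree at least three in the subtree. A finite tree has at least as many leaves as vertices of degree at least three, and so
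\[
\#\{s\in C':\mu(s)\geq t\}\leq\tfrac12\,\#\{s\in C:\mu(s)\geq 2t/3\}.
\]
Integrating over $t$ gives $\mu(C')\leq\frac34\mu(C)$.

Finally, let each $x\in S$ send mass $\mu(y)/\mu(C_M(x))$ to each $M$-good vertex $y\in C_M(x)$. The integrand on the left side of \eqref{E:mtp} is at most $\frac34\one(o\in S)$, while the integrand on the right is the indicator that $o$ is an $M$-good vertex of $S$. Thus
\[
\nu(o\in S\text{ and $o$ is $M$-good})\leq\tfrac34\,\nu(o\in S).
\]
Letting $M\to\infty$ gives $\nu(o\in S)\leq\frac34\nu(o\in S)$, and hence $\nu(o\in S)=0$.
\end{proof}

The following lemma is deterministic. Its first step is a standard way of linking rays by Menger's theorem; compare \cite{BEE}.

\begin{lem}[Rewiring]\label{L:rewire}
Let $t$ be a spanning tree of $G$, let $\omega$ be a clique end of $G$, and let $\xi_1,\dots,\xi_k$ be distinct ends of $t$ lying in $\omega$. Colour each $\xi_j$ red or blue, using both colours. Then there is an $F\in\Omega$, differing from $t$ in finitely many edges, that has the red ends in one component and the blue ends in the other.
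\end{lem}

\begin{proof}
Let $Z_1,\dots,Z_k$ be disjoint connected sets, pairwise joined by edges, such that $Z_i$ contains a ray $Q_i$ of $\omega$. Choose finite connected sets $X_i\subset Z_i$ that are still pairwise joined by edges and such that $X_i$ meets $Q_i$. Put $X=\bigcup_iX_i$. By passing to a tail, we may assume that $Q_i$ meets $X$ exactly in its first vertex $q_i$. Let $R_1,\dots,R_k$ be disjoint rays of $t$ that represent $\xi_1,\dots,\xi_k$ and avoid $X$.

All these rays belong to $\omega$, so for each pair $i,j$ we can choose $k$ disjoint paths from $Q_i$ to $R_j$ that avoid $X$. Let $Y_0$ be the finite graph formed by all these paths together with initial segments of the $Q_i$ long enough to contain their starting points. Choose a vertex $r_j$ of $R_j$ beyond the last vertex of $R_j$ in $Y_0$, and form $Y$ by adding to $Y_0$ the initial segment of each $R_j$ up to $r_j$.

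A set of fewer than $k$ vertices misses some $Q_i$, some $R_j$, and one of the $k$ paths chosen between them. It therefore does not separate $\{q_1,\dots,q_k\}$ from $\{r_1,\dots,r_k\}$ in $Y$. By Menger's theorem there are $k$ disjoint paths between these two sets in $Y$. After relabelling the $X_i$ and $q_i$, we may call these paths $P_1,\dots,P_k$, with $P_j$ running from $q_j$ to $r_j$. Let $Z_j'$ be the union of $X_j$, $P_j$ and the tail of $R_j$ from $r_j$. Since $Y$ meets $X$ only in the $q_i$, and meets these tails only in the $r_j$, the sets $Z_j'$ are disjoint. They are also connected and pairwise joined by edges.

Let $S$ be the vertex set of a finite subtree of $t$ containing all vertices of $X$ and $Y$. The part of $Z_j'$ outside $S$ is a tail of $R_j$, and lies in a single branch at $S$. These $k$ branches are distinct, because each ray uses the edge attaching its branch to $S$. Now contract each branch at $S$ to a point in $G$. This gives a connected multigraph with finitely many vertices, in which the images of the $Z_j'$ are still disjoint. The union of the red images is connected, as is the union of the blue images. By adding neighbouring vertices one at a time, extend these two sets to a partition of the multigraph into two connected sets, and choose a spanning tree of each. The edges of these two finite trees, together with the edges of $t\setminus S$, form the required forest.
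\end{proof}

\begin{prop}\label{P:eight}
Almost surely, at most eight seams of $T$ lie in each clique end of $G$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:nu}, a.s.\ the conclusion of Proposition~\ref{P:four} holds for every $F\in\Omega$ that differs from $T$ in finitely many edges. Suppose that nine seams of $T$ lie in one clique end. If we colour the ends that they use by independent fair coin tosses, the expected number of these seams that receive both colours is $9/2$. So in some colouring at least five of them do. Applying Lemma~\ref{L:rewire} to this colouring gives a forest in which five seams have one end in each component, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T:minor}}\label{S:minorproof}

In a one-ended graph, a set with finite boundary is either finite or has finite complement. We need a version of this for sets with light boundary. Let $K_r$ be the group of automorphisms that fix $B(r)$ pointwise. Then $K_0=\Stab(o)$ is compact in the topology of pointwise convergence, each $K_r$ is an open normal subgroup of finite index in $K_0$, and the cosets of these subgroups generate the Borel $\sigma$-algebra of $K_0$.

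\begin{lem}\label{L:density}
Let $G$ be one-ended and transitive, and let $A\subseteq V$ be such that $\partial A$ is light. Then there is a number $c\in\{0,1\}$ such that, for every $r\geq0$,
\[
u_r(x):=\frac{|A\cap K_rx|}{|K_rx|}\longrightarrow c\qquad\text{as }x\to\infty .
\]
\end{lem}

We call $c$ the \textbf{density} of $A$.

\begin{proof}
Fix $r$, and for each orbit $O$ of $K_r$ put $b(O)=|\partial A\cap O|/|O|$. The definition of the weights gives $|K_0x|\geq1/\mu(x)$, and hence
\begin{equation}\label{E:orbits}
\sum_Ob(O)=\sum_{x\in\partial A}\frac1{|K_rx|}\leq[K_0:K_r]\,\mu(\partial A)<\infty .
\end{equation}
If $g$ is a Haar-distributed element of $K_r$, then $u_r(x)$ is the probability that $gx\in A$, and $b(K_rx)$ is the probability that $gx\in\partial A$. It follows that $|u_r(x)-u_r(y)|\leq b(K_rx)$ whenever $x$ and $y$ are adjacent.

All but finitely many vertices lie in the unique infinite component of $G\setminus B(n)$. Join two such vertices $x$ and $y$ by a path avoiding $B(n)$, project this path to the graph of $K_r$-orbits, and erase its loops. The result visits each orbit at most once, and $u_r$ is constant on orbits, so
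\[
|u_r(x)-u_r(y)|\leq\sum_{O\,:\,O\cap B(n)=\emptyset}b(O).
\]
By \eqref{E:orbits}, the right side tends to zero as $n\to\infty$. Thus $u_r$ has a limit at infinity. Since $u_0(x)$ is the average of $u_r$ over $K_0x$, this limit $c$ does not depend on $r$.

To see that $c\in\{0,1\}$, let $x_0,x_1,\dots$ be a geodesic ray from $o$. The orbits $K_0x_n$ are distinct. By \eqref{E:orbits} and the Borel--Cantelli lemma, for Haar-a.e.\ $g\in K_0$ the ray $(gx_n)_{n\geq0}$ visits $\partial A$ only finitely often, so that $\one(gx_n\in A)$ converges to a limit $\psi(g)\in\{0,1\}$. The average of $\psi$ over any coset $K_rg$ is $\lim_nu_r(gx_n)=c$. As the cosets generate the Borel $\sigma$-algebra, $\psi=c$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:minor}]
The unique end of $G$ is a clique end. By Proposition~\ref{P:eight}, a.s.\ at most $16$ ends of $T$ belong to seams. We will deduce that $\dim\cH\leq17$.

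Fix edges $e_1,\dots,e_{18}$, and let $r$ be large enough that $B(r)$ contains their endpoints. Let $S$ be the vertex set of the subtree of $T$ spanned by $B(r)$. Each function $\chi_T(\cdot,e_i)$ is constant on each branch at $S$.

Let $A$ be a branch at $S$ and let $f$ be the edge of $T$ attaching it to $S$, so that $\partial A=V(W(T-f))$. If $\partial A$ is not vanishing, then there are infinitely many edges between $A$ and its complement whose endpoints have weights bounded away from zero. Along a subsequence, their endpoints converge to an end of $T$ in $A$ and to an end of $T$ outside $A$, and these form a seam. Hence $\partial A$ is vanishing for all but at most $16$ branches. By Lemmas~\ref{L:nu} and~\ref{L:light}, a.s.\ every branch with vanishing boundary has light boundary, and so has density $0$ or $1$. Since the branches are disjoint, at most one has density $1$.

Let $N$ be the union of $S$ and all branches with light boundary and density $0$. We have shown that $V\setminus N$ is a.s.\ a union of at most $17$ branches. The law of $N$ is invariant under $K_r$, so that by bounded convergence
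\[
\P(x\in N)=\E\left[\frac{|N\cap K_rx|}{|K_rx|}\right]\longrightarrow0\qquad\text{as }x\to\infty .
\]
If $x_1,\dots,x_{18}$ all lie outside $N$, then two of them are in the same branch, and the matrix $(\chi_T(x_j,e_i))$ is singular. Lemma~\ref{L:det} therefore gives
\begin{equation}\label{E:rank}
\big|\det\big(v_{e_i}(x_j)\big)_{i,j\leq18}\big|\leq18!\sum_{j=1}^{18}\P(x_j\in N)\longrightarrow0
\qquad\text{as }x_1,\dots,x_{18}\to\infty .
\end{equation}

Consider the limit points, as $x\to\infty$, of the vectors $(v_{e_i}(x))_{i\leq18}\in[-1,1]^{18}$. By \eqref{E:rank}, any $18$ of these limit points are linearly dependent, so they all lie in one hyperplane through the origin. Thus there are numbers $a_1,\dots,a_{18}$, not all zero, such that $\phi=\sum_ia_iv_{e_i}$ tends to zero at infinity.

For $\eps>0$, the function $\phi_\eps=\operatorname{sgn}(\phi)\max\{|\phi|-\eps,0\}$ is finitely supported and satisfies $|\nabla\phi_\eps|\leq|\nabla\phi|$. By dominated convergence, $\nabla\phi_\eps\to\nabla\phi$ in $\ell^2(E)$ as $\eps\to0$, and so $\nabla\phi\in\cD_0$. Since $\nabla\phi=\sum_ia_iP_{\cD}\one_{e_i}$ by Lemma~\ref{L:det}, we conclude that $\sum_ia_iP_{\cH}\one_{e_i}=0$.

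The edges $e_i$ were arbitrary, and the vectors $P_{\cH}\one_e$ span a dense subspace of $\cH$. Hence
\[
\sum_{e\in E}\|P_{\cH}\one_e\|^2=\dim\cH\leq17 .
\]
The summand is constant on each $\Aut(G)$-orbit of edges, and every such orbit is infinite. So every summand is zero, $\cH=\{0\}$, and the FUSF and WUSF have the same law.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

\begin{proof}
If $G$ has at most quartic growth, then its WUSF is a.s.\ connected by Theorem~\ref{T:BLPS}, and so is its FUSF by stochastic domination. If $G$ is planar, then by Theorem~\ref{T:Babai} it is a bounded degree graph with a proper embedding in the plane, and its FUSF is a.s.\ connected by \cite[Theorem 1.1]{HN}.

Conversely, suppose that $G$ is not planar and that its FUSF is connected with positive probability. By Theorem~\ref{T:BLPS} this probability is one, and by Theorem~\ref{T:Thomassen} the graph has an infinite complete minor. Theorem~\ref{T:minor} shows that the WUSF is connected a.s., so $G$ has at most quartic growth by Theorem~\ref{T:BLPS}.
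\end{proof}

\section{Groups with many ends}\label{S:groups}

In Sections~\ref{S:subgroups} and~\ref{S:rays}, $G$ is a Cayley graph of a finitely generated group $\Gamma$, acting on the left, and \emph{the FUSF $T$ of $G$ is connected a.s.} All weights equal one. We will compare two bounds on the number of ends of $T$ that lie in the end of $G$ determined by a one-ended vertex stabiliser.

\subsection{One-ended subgroups}\label{S:subgroups}

\begin{lem}\label{L:sixteen}
Almost surely, at most $16$ ends of $T$ lie in each clique end of $G$.
\end{lem}

\begin{proof}
Suppose that $17$ ends of $T$ lie in an end $\omega$ of $G$. Choose a finite subtree such that they belong to distinct branches $A_1,\dots,A_{17}$, and let $R_j\subseteq A_j$ be a ray representing the $j$th of them. Fix $j$ and $i\neq j$. There are infinitely many disjoint paths in $G$ from $R_j$ to $R_i$, and each contains an edge between $A_j$ and its complement. The endpoints of these edges converge to $\omega$ in $G$, since any finite set meets only finitely many of the paths. Passing to a subsequence, we obtain a seam of $T$ that lies in $\omega$ and has an end in $A_j$. Thus at least $17$ ends belong to seams lying in $\omega$, and there are at least nine such seams. The claim follows from Proposition~\ref{P:eight}.
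\end{proof}

Let $H$ be a finitely generated one-ended subgroup of $\Gamma$. Let $U$ be the set of vertices within distance $\rho$ of $H$, where $\rho$ is large enough that $G[U]$ is connected. Then $H$ acts freely on $U$ with finitely many orbits. So $G[U]$ is rough-isometric to the Cayley graphs of $H$, and in particular is one-ended. Let $\omega_H$ be the end of $G$ containing its rays. Every sequence in $U$ that tends to infinity converges to $\omega_H$.

\begin{lem}\label{L:clique}
If $H$ is not virtually a surface group, then $\omega_H$ is a clique end.
\end{lem}

\begin{proof}
We use the contraction argument of Babai \cite{Babai77}. Lifting a spanning tree of the graph of $H$-orbits gives a finite connected subset of $U$ that contains exactly one vertex of each orbit. Its translates by $H$ partition $U$. Contracting each of them to a point turns $G[U]$ into a locally finite Cayley graph of $H$. This graph is not planar by Theorem~\ref{T:Babai}, so it has an infinite complete minor by Theorem~\ref{T:Thomassen}. Hence $G[U]$ has one too.
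\end{proof}

\begin{lem}\label{L:block}
Suppose that $\Gamma$ acts on a tree $\cT$ with finitely many orbits of edges and finite edge stabilisers, and that $H$ is the stabiliser of a vertex $v$. If $\rho$ is sufficiently large, then there is an integer $D\geq1$ such that the set of neighbours in $U$ of each component of $G\setminus U$ has diameter at most $D$ in $G$.
\end{lem}

\begin{proof}
For each edge $\tau$ of $\cT$ incident to $v$, let $A_\tau$ be the set of $g\in\Gamma$ such that $\tau$ separates $gv$ from $v$. These sets partition $\Gamma\setminus H$. An edge $\{g,gs\}$ of $G$ has exactly one endpoint in $A_\tau$ if and only if $g^{-1}\tau$ lies on the path from $v$ to $sv$. There are finitely many generators $s$ and the stabiliser of $\tau$ is finite, so $\partial A_\tau$ is finite. The edges at $v$ form finitely many $H$-orbits. Hence the sets $\partial A_\tau$ have uniformly bounded diameter, and they are all contained in $U$ if $\rho$ is large.

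A component of $G\setminus U$ avoids $H$ and every $\partial A_\tau$, so it lies, together with its neighbours, in a single set $A_\tau$. Each of its neighbours in $U$ is joined to $H$ by a path of length at most $\rho$. This path must leave $A_\tau$, so the neighbour is within distance $\rho$ of $\partial A_\tau$.
\end{proof}

\subsection{Disjoint rays from Wilson's algorithm}\label{S:rays}

We recall two facts about a finite connected graph with a non-empty set of vertices $Y$. First, its uniform spanning tree stochastically dominates, as a set of edges, the uniform spanning tree of the graph in which $Y$ is identified to a point \cite[Section 10.1]{LP}. Second, the latter tree can be generated by \textbf{Wilson's algorithm} \cite{Wilson}: starting from $Y$ and taking the vertices in any order, one repeatedly adds the loop-erasure of an independent random walk run until it hits the part already built. Consequently, the probability that the uniform spanning tree of the original graph contains disjoint paths from $x_1,\dots,x_k$ to $Y$ is at least the probability that independent random walks from these vertices, stopped on hitting $Y$, are pairwise disjoint.

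The next proposition adapts the argument of \cite{Pem91,BLPS} in dimensions five and above. We use a Sobolev inequality so that the estimates do not depend on the behaviour of the walks outside $U$.

\begin{prop}\label{P:rays}
In the setting of Lemma~\ref{L:block}, suppose that $H$ does not have at most quartic growth. Then with probability at least $1/2$, at least $17$ ends of $T$ lie in $\omega_H$.
\end{prop}

\begin{proof}
We write $\preceq$ for an inequality up to a constant factor depending only on $G$ and $U$. By Gromov's theorem and the integrality of the growth degree of a nilpotent group, balls of radius $r$ in $G[U]$ have at least a constant times $r^5$ vertices. By a theorem of Varopoulos, this implies the five-dimensional Sobolev inequality
\begin{equation}\label{E:sobolev}
\|\psi\|_{\ell^{10/3}(U)}^2\preceq\sum_{e\in E(G[U])}\nabla\psi(e)^2
\qquad\text{for all finitely supported }\psi:U\to\mathbb R .
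\end{equation}
See \cite[Sections 4, 5 and 14]{Woess} for these facts.

Let $X\subset U$ be a set of $m\geq17$ vertices, where $m$ will be chosen below. Take $R$ with $X\subseteq B(R-1)$, and put
\[
Y=\{u\in U:R\leq d(o,u)<R+D\}.
\]
By Lemma~\ref{L:block}, successive visits of any path to $U$ are at distance at most $D$. So a path from $X$ first enters $U\setminus B(R-1)$ at a vertex of $Y$.

Let $n$ be large enough that $G_n$ contains $B(R+D)$, and let $\cE(\phi,\psi)=\sum_{e\in E(G_n)}\nabla\phi(e)\nabla\psi(e)$. Start a simple random walk on $G_n$ from each vertex of $X$, independently, and stop it on hitting $Y$. For $u\notin Y$, let $\phi(u)$ be the expected total number of visits of these walks to $u$, divided by the degree of $u$ in $G_n$. Set $\phi=0$ on $Y$ and outside $G_n$. Then $\phi$ vanishes on $U\setminus B(R-1)$, and
\begin{equation}\label{E:green}
\cE(\phi,\psi)=\sum_{x\in X}\psi(x)\qquad\text{for every $\psi$ that vanishes on $Y$.}
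\end{equation}

Let $N(s)=\#\{u\in U:\phi(u)\geq s\}$. The function $\psi=\min\{\phi,s\}$ satisfies $\cE(\psi,\psi)\leq\cE(\phi,\psi)\leq ms$, so \eqref{E:sobolev} gives $s^2N(s)^{3/5}\preceq ms$. Taking $\psi=\phi$ in \eqref{E:sobolev} and \eqref{E:green} and using H\"older's inequality gives $\|\phi\|_{\ell^{10/3}(U)}\preceq m^{7/10}$. Therefore
\[
N(s)\preceq\min\big\{m^{5/3}s^{-5/3},\ m^{7/3}s^{-10/3}\big\}.
\]
Using the first bound for $s\leq m^{2/5}$ and the second for $s>m^{2/5}$, we obtain
\[
\sum_{u\in U}\phi(u)^2=\int_0^\infty2sN(s)\,ds\preceq m^{9/5}.
\]

If two of the walks share a vertex $z$, then they visit vertices $u,u'\in U\setminus Y$, respectively, with $d(u,u')\leq2D$. Indeed, if $z\in U\setminus Y$ we may take $u=u'=z$, and otherwise we take the last vertex of $U$ that each walk visits strictly before reaching $z$. The expected number of intersecting pairs of walks is thus
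\[
\preceq\sum_{\substack{u,u'\in U\\ d(u,u')\leq2D}}\phi(u)\phi(u')\preceq\sum_{u\in U}\phi(u)^2\preceq m^{9/5}.
\]
So if we choose $17$ of the $m$ walks uniformly at random, the probability that some two of them intersect is $\preceq m^{-1/5}$. Fix $m$ large enough that this probability is at most $1/2$, and fix $X$. These choices do not depend on $R$ or $n$.

By the facts recalled above, $T_n$ contains $17$ disjoint paths from $X$ to $Y$ with probability at least $1/2$. This event is determined by the subtree spanned by $X\cup Y$, so by Section~\ref{S:usf} the same bound holds for $T$. With probability at least $1/2$, then, $T$ contains such paths for infinitely many $R$. On this event we may pass to a subsequence along which the paths converge to $17$ disjoint rays of $T$. The far endpoints of the paths converge in $T$ to the ends of these rays. They also converge in $G$ to $\omega_H$, since they belong to $U$ and tend to infinity. Hence all $17$ ends lie in $\omega_H$.
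\end{proof}

\subsection{Proof of Theorem \ref{T:groups}}

\begin{proof}
Assume condition 2. Choose the standard generating set in each surface factor, and any finite generating set in each nilpotent factor. Each factor then has a Cayley graph with a.s.\ connected FUSF, by \cite[Theorem 1.1]{HN} and Theorem~\ref{T:BLPS} respectively. The Cayley graph of the free product with respect to the union of these generating sets consists of copies of these graphs glued at cut vertices, and each of its cycles lies in a single copy. Its FUSF is therefore the union of independent FUSFs of the copies, and is connected a.s.

Now assume condition 1. A finite index subgroup of an accessible group is accessible, as one sees by restricting the action on the tree. So we may suppose that $\Gamma$ itself has a Cayley graph with a.s.\ connected FUSF. Let $\cT$ be a tree as in the definition of accessibility, subdivided if necessary so that no edge is inverted, and let $H$ be a one-ended vertex stabiliser. If $H$ is not virtually a surface group, then a.s.\ at most $16$ ends of $T$ lie in $\omega_H$, by Lemmas~\ref{L:sixteen} and~\ref{L:clique}. Proposition~\ref{P:rays} then shows that $H$ has at most quartic growth, so that it is virtually nilpotent by Gromov's theorem.

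The rest is a standard application of Bass--Serre theory \cite{Serre}. The group $\Gamma$ is the fundamental group of a finite graph of groups with finite edge groups. We have shown that each vertex group $H$ has a torsion-free normal subgroup $H'$ of finite index that is trivial, a surface group, or nilpotent of at most quartic growth. The edge groups embed in the finite quotients $H/H'$. Replacing each $H$ by $H/H'$ thus gives a homomorphism from $\Gamma$ onto the fundamental group of a finite graph of finite groups, and such a group has a free subgroup of finite index. The preimage of this free subgroup has finite index in $\Gamma$. It acts on $\cT$ with finitely many orbits of edges, with trivial edge stabilisers, and with vertex stabilisers that are conjugate in $\Gamma$ to the groups $H'$. It is therefore a free product of finitely many copies of these groups and of $\Z$, which is condition 2.
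\end{proof}

\section{A remark and a problem}\label{S:end}

\subsection{A remark}

\begin{remark}[Subgroups, without accessibility]\label{R:subgroups}
Let $\Gamma$ be any finitely generated group that has a Cayley graph with a.s.\ connected FUSF. Then \emph{every finitely generated one-ended subgroup $H$ of $\Gamma$ is amenable or virtually a surface group.}

Indeed, suppose that $H$ is not virtually a surface group. Lemmas~\ref{L:sixteen} and~\ref{L:clique} do not involve an action on a tree, and they show that a.s.\ only finitely many ends of $T$ lie in $\omega_H$. In particular, only countably many rays of $T$ belong to $\omega_H$. Retain each edge of $T$ independently with probability $p<1$. Almost surely none of these rays is retained in full. A cluster containing infinitely many vertices of $H$ would contain such a ray, so every cluster meets $H$ in a finite set.

We have obtained an $H$-invariant random partition of $H$ into finite sets. Since $T$ is connected, any two given elements of $H$ are in the same part with probability tending to one as $p\to1$. Fix a Cayley graph of $H$. By the mass-transport principle on $H$, the expected proportion of the part containing the identity that has a neighbour in another part equals the probability that the identity has such a neighbour. This tends to zero, so $H$ is amenable.
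\end{remark}

\subsection{A problem}

Accessibility entered the proof of Theorem~\ref{T:groups} by providing a splitting of $\Gamma$ whose infinite vertex groups are one-ended. Inaccessible finitely generated groups exist \cite{Dun93}. For these we have Remark~\ref{R:subgroups}, but we do not know whether the full classification holds.

\begin{question}
Is the free uniform spanning forest almost surely disconnected on every Cayley graph of every inaccessible finitely generated group?
\end{question}

A positive answer would extend Theorem~\ref{T:groups} to all infinite finitely generated groups.

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Adams} S.~Adams. Trees and amenable equivalence relations. \emph{Ergodic Theory Dynam. Systems} 10 (1990), 1--14.

\bibitem{ABIT} M.~Alexy, M.~Borb\'enyi, A.~Imolay and \'A.~Tim\'ar. Connectedness of the free uniform spanning forest as a function of edge weights. \emph{Electron. Commun. Probab.} 27 (2022).

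\bibitem{AHNR} O.~Angel, T.~Hutchcroft, A.~Nachmias and G.~Ray. Hyperbolic and parabolic unimodular random maps. \emph{Geom. Funct. Anal.} 28 (2018), 879--942.

\bibitem{Babai77} L.~Babai. Some applications of graph contractions. \emph{J. Graph Theory} 1 (1977), 125--130.

\bibitem{Babai97} L.~Babai. The growth rate of vertex-transitive planar graphs. In \emph{Proc. 8th ACM--SIAM Symposium on Discrete Algorithms} (1997), 564--573.

\bibitem{BLPS99} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Group-invariant percolation on graphs. \emph{Geom. Funct. Anal.} 9 (1999), 29--66.

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29 (2001), 1--65.

\bibitem{BEE} N.~Bowler, C.~Elbracht, J.~Erde, J.~P.~Gollin, K.~Heuer, M.~Pitz and M.~Teegen. Topological ubiquity of trees. \emph{J. Combin. Theory Ser. B} 157 (2022).

\bibitem{BK} R.~M.~Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121 (1989), 501--505.

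\bibitem{CTT} R.~Chen, G.~Terlov and A.~Tserunyan. Nonamenable subforests of multi-ended quasi-pmp graphs. arXiv:2211.07908.

\bibitem{Dun85} M.~J.~Dunwoody. The accessibility of finitely presented groups. \emph{Invent. Math.} 81 (1985), 449--457.

\bibitem{Dun93} M.~J.~Dunwoody. An inaccessible group. In \emph{Geometric Group Theory, Vol.~1}, London Math. Soc. Lecture Note Ser. 181 (1993), 75--78.

\bibitem{EGL} L.~Esperet, U.~Giocanti and C.~Legrand-Duchesne. The structure of quasi-transitive graphs avoiding a minor with applications to the domino problem. \emph{J. Combin. Theory Ser. B} 169 (2024).

\bibitem{GS} E.~Gwynne and J.~Sung. Random walk reflected off of infinity, with applications to uniform spanning forests and supercritical Liouville quantum gravity. arXiv:2506.18827.

\bibitem{HN17} T.~Hutchcroft and A.~Nachmias. Indistinguishability of trees in uniform spanning forests. \emph{Probab. Theory Related Fields} 168 (2017), 113--152.

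\bibitem{HN} T.~Hutchcroft and A.~Nachmias. Uniform spanning forests of planar graphs. \emph{Forum Math. Sigma} 7 (2019), e29. arXiv:1603.07320.

\bibitem{KKW} A.~Kassel, R.~Kenyon and W.~Wu. Random two-component spanning forests. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015), 1457--1464.

\bibitem{LY} X.~Li and Y.~Yu. A zero-one law for swap-invariant events in uniform spanning forests. arXiv:2610.00938.

\bibitem{Lin} P.~A.~Linnell. On accessibility of groups. \emph{J. Pure Appl. Algebra} 30 (1983), 39--46.

\bibitem{Lyons} R.~Lyons. Determinantal probability measures. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 98 (2003), 167--212.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{Pem91} R.~Pemantle. Choosing a spanning tree for the integer lattice uniformly. \emph{Ann. Probab.} 19 (1991), 1559--1574.

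\bibitem{PP} R.~Pemantle and Y.~Peres. Nonamenable products are not treeable. \emph{Israel J. Math.} 118 (2000), 147--155.

\bibitem{PT} G.~Pete and \'A.~Tim\'ar. The free uniform spanning forest is disconnected in some virtually free groups, depending on the generator set. \emph{Ann. Probab.} 50 (2022). arXiv:2006.06387.

\bibitem{Serre} J.-P.~Serre. \emph{Trees}. Springer, 1980.

\bibitem{Tho} C.~Thomassen. The Hadwiger number of infinite vertex-transitive graphs. \emph{Combinatorica} 12 (1992), 481--491.

\bibitem{Timar} \'A.~Tim\'ar. Indistinguishability of the components of random spanning forests. \emph{Ann. Probab.} 46 (2018), 2221--2242.

\bibitem{Wilson} D.~B.~Wilson. Generating random spanning trees more quickly than the cover time. In \emph{Proc. 28th ACM Symposium on the Theory of Computing} (1996), 296--303.

\bibitem{Woess} W.~Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.

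\end{thebibliography}
}

\end{document}
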